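# Global branches of asymmetric vortex patch pairs, and the Sadovskii limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hassainia and Hmidi constructed steady pairs of small, unequal vortex patches near two point vortices. For all nonzero vorticities and all areas, we show that concentrated pairs are unique and extend to a global curve of analytic pairs. Along this curve, the minimum of the relative fluid speed on the patch boundaries tends to zero. For equal and opposite vortices we also identify the end of the curve: every limit is a touching (Sadovskii) pair with right-angle corners.

## 1. Introduction

Write $z=x+iy$ and $N(z)=\frac1{2\pi}\log|z|$. Fix vorticities $\omega_1,\omega_2\neq0$ and areas $A_1,A_2>0$, and put $\Gamma_j=\omega_jA_j$.

A *steady pair* consists of bounded Jordan domains $D_1,D_2$, with $C^1$ boundaries, disjoint closures and $|D_j|=A_j$, together with $\Omega\in\mathbb R$ and $\xi\in\mathbb R^2$, such that
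$$
\Psi=\psi_1+\psi_2-\tfrac12\Omega|z|^2-\xi\cdot z,\qquad \psi_j=\omega_jN*1_{D_j},
$$
equals a constant $c_j$ on each $\partial D_j$. The vorticity $\omega_11_{D_1}+\omega_21_{D_2}$ then moves rigidly under the Euler equations, and $\nabla^\perp\Psi$ is the velocity relative to the patches.

### Previous results

**Local existence.** Hmidi and Mateu [HM] constructed symmetric pairs near point vortices, and Hassainia and Hmidi [HH] constructed asymmetric ones. General nondegenerate point configurations are treated in [Wa, HW]. All these results require small patches. Uniqueness of concentrated symmetric translating pairs is proved in [CQZZ].

**Global continuation.** The strongest result I know is due to García and Haziot [GH], following [HMW], and concerns symmetric pairs only. Along their curves the smaller of two quantities tends to zero: the distance between the patches, and the minimal angular component of the relative velocity on the boundary.

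**Touching pairs.** Sadovskii patches were constructed directly in [CJS, HT], and the geometry of the variational ones was determined in [QSW]. The work of Pierrehumbert [Pi] and Overman [Ov] suggests that the symmetric translating branch ends at such a pair, with right angles. Whether this branch converges to a touching pair is listed as open in [QZ, §1.2].

### New results

**Theorem 1.** *For all $\omega_1,\omega_2\ne0$ and $A_1,A_2>0$ there is a continuous curve of steady pairs, indexed by $s\in(0,\infty)$, which locally admits analytic parametrizations. The patches have analytic boundaries and are symmetric about the $x$-axis. Moreover:*

**(a)** *An initial arc $\mathcal A$ is parametrized by the distance $d\in[d_0,\infty)$ between the centroids, with $d\to\infty$ as $s\to0$. On $\mathcal A$ the patches are strictly convex, and they tend to discs as $d\to\infty$. The curve never returns to $\mathcal A$. If $\Gamma_1+\Gamma_2=0$, all pairs on the curve translate. Otherwise they rotate with angular velocity $\Omega(s)$ about their centre of vorticity.*

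**(b)** *There is $\eta>0$ such that every steady pair with $\max_j\operatorname{diam}D_j\le\eta\operatorname{dist}(D_1,D_2)$ lies on $\mathcal A$, up to a rigid motion. No symmetry or closeness to discs is assumed.*

**(c)** *The curve ends in stagnation:*
$$
\lim_{s\to\infty}\ \min_{\partial D_1(s)\cup\partial D_2(s)}|\nabla\Psi_s|=0 .
$$

To recover the existence theorem of [HH], take $\omega_j=\gamma_j/b_j^2$, $A_j=\pi b_j^2$ and centroid distance $d/\varepsilon$, and replace the vorticity $\omega$ by $\varepsilon^{-2}\omega(\cdot/\varepsilon)$. This uses only the arc $\mathcal A$. (We fix areas where [HH] fixes conformal radii.)

Part (c) is new even for symmetric pairs. It concerns the full velocity rather than one component, and there is no separate collision alternative.

**Theorem 2.** *Let $\omega_1=-\omega_2=1$ and $A_1=A_2=1$. Place the origin midway between the centroids. Then $D_1(s)$ is the mirror image of $D_2(s)\subset H=\{x>0\}$. As $s\to\infty$, the patches stay in a fixed ball, their speed stays between two positive constants, and*
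$$
\operatorname{dist}(D_1(s),D_2(s))\to0 .
$$
*In particular, every positive distance occurs on the curve.*

*Every sequence $s_n\to\infty$ has a subsequence along which $1_{D_2(s_n)}\to1_D$ in $L^1$ and $\Psi_{s_n}$ converges in $C^1_{\rm loc}$. The domain $D$ and its mirror image form a translating solution, and*
$$
D=\{0<x<b,\ |y|<l(x)\},\qquad l\in C[0,b],\quad l(0)>0,\quad l'(0)=0 .
$$
*The set $\partial D\cap H$ is a single $C^1$ arc without stagnation points. Thus the limiting patches share a segment, and their free boundaries meet it at right angles.*

By Theorem 1(b) and scaling, this curve is the analytic continuation of the translating branch of [HM]. Unlike [GH], we do not stop the curve if a boundary ceases to be a polar graph. We do not prove uniqueness of the limit in Theorem 2, and we do not identify the limiting shapes for other parameters.

## 2. Preliminaries

### Identities

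Let $j'=3-j$, and let $z_j$ be the centroid of $D_j$. Since the areas are fixed,
$$
\|\nabla\psi_j\|_{C^\beta(\mathbb R^2)}\le C_\beta\qquad(0<\beta<1).\tag{1}
$$

Let $v_j$ be the torsion function: $-\Delta v_j=1$ in $D_j$, and $v_j=0$ on and outside $\partial D_j$. Put $T_j=\int v_j$. Then
$$
\Psi=c_j-(\omega_j-2\Omega)v_j\quad\text{in }D_j.\tag{2}
$$
We use the Saint-Venant inequality. For an open set $O$ of finite area, $T(O)\le|O|^2/(8\pi)$, with equality only if $O$ is a disc up to a null set (see [BDV]). The idea of combining it with virial identities comes from [GPSY].

Since $\int_{D_j}\nabla\Psi=0$ and $\nabla N$ is odd,
$$
\Omega z_j+\xi=m_j:=\frac1{A_j}\int_{D_j}\nabla\psi_{j'},\qquad \Gamma_1m_1+\Gamma_2m_2=0.\tag{3}
$$
Integrating $(z-z_j)\cdot\nabla\Psi$ over $D_j$ and symmetrizing the self-interaction gives
$$
\frac{\omega_jA_j^2}{4\pi}+\int_{D_j}(z-z_j)\cdot\nabla\psi_{j'}-\Omega\int_{D_j}|z-z_j|^2=2(\omega_j-2\Omega)T_j.\tag{4}
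$$
If $\Omega=0$, the same computation for $\sum_j\omega_j\int_{D_j}z\cdot\nabla\Psi$ gives
$$
\frac{(\Gamma_1+\Gamma_2)^2}{4\pi}-\xi\cdot(\Gamma_1z_1+\Gamma_2z_2)=2\sum_j\omega_j^2T_j.\tag{5}
$$

### Conformal coordinates

Fix $\alpha\in(0,1)$ and write $w=e^{it}\in\mathbb T$. Let $X$ be the real Banach space of $\Phi\in C^{2,\alpha}(\mathbb T)$ of the form
$$
\Phi(w)=rw+\sum_{n\ge0}a_nw^{-n},\qquad r\in\mathbb R,\ a_n\in\mathbb C.
$$
Let $X_{\rm sym}$ be the subspace with all $a_n$ real.

Call $\Phi$ *admissible* if $r>0$ and $\Phi$ is a positively oriented embedding. This is an open condition. By the argument principle, an admissible $\Phi$ is the exterior conformal map of a Jordan domain $D$. The Cauchy–Pompeiu formula gives
$$
\overline{\nabla N*1_D}\,(\Phi(w))=-\frac1{4\pi i}\int_{\mathbb T}\frac{\overline{\Phi(\zeta)}-\overline{\Phi(w)}}{\Phi(\zeta)-\Phi(w)}\Phi'(\zeta)\,d\zeta.\tag{6}
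$$
By [LP], for each $k\ge1$ the right side is a real-analytic map from $C^{k,\alpha}$ embeddings to $C^{k,\alpha}$.

Let $\nu$ be the outer normal. If $\Phi$ is smooth and admissible, then
$$
h\mapsto h\cdot\nu=|\Phi'|\operatorname{Re}\frac{h}{w\Phi'}\tag{7}
$$
is an isomorphism from $X$ onto $C^{2,\alpha}(\mathbb T;\mathbb R)$, and from $X_{\rm sym}$ onto the even functions. Indeed, $h/(w\Phi')$ is an arbitrary $C^{2,\alpha}$ function holomorphic outside the disc and real at infinity.

Finally, for real $C^1$ functions $g$, the divergence theorem gives
$$
\int_D\nabla g=i\int_0^{2\pi}\Phi\,\partial_t(g\circ\Phi)\,dt.\tag{8}
$$

**Lemma 3.** *Consider a sequence of steady pairs and fix $j$. Suppose that $\partial D_j^n$ converges in $C^1$ to a Jordan curve $\Sigma$, that $|\nabla\Psi^n|\ge\delta>0$ on $\partial D_j^n$, and that $\nabla(\Psi^n-\psi^n_j)$ converges with all derivatives near $\Sigma$. Then the exterior conformal maps $\Phi_n$ converge in $X$ to an admissible map.*

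*Proof.* We use classical facts from [Po, Chs. 2–3] and standard estimates for conjugate functions. By Radó's theorem, $\Phi_n$ converges uniformly to the exterior map of $\Sigma$. By Lindelöf's theorem, $\theta_n=\arg\Phi_n'$ is continuous on $\mathbb T$. It has mean zero, and
$$
e^{i\theta_n}=\pm\bar w\,\frac{\nabla\Psi^n}{|\nabla\Psi^n|}\circ\Phi_n.\tag{9}
$$
Hence $\theta_n$ converges uniformly. Zygmund's exponential estimate for conjugate functions then bounds $\Phi_n'$ in every $L^p$, $p<\infty$. So $\Phi_n$ is bounded in every $C^\beta$, $\beta<1$.

By (1) and (9), the same holds for $\theta_n$, which therefore converges in $C^\alpha$. By Privalov's theorem, $\log\Phi_n'$ converges in $C^\alpha$. Thus $\Phi_n$ converges in $C^{1,\alpha}$ to an embedding. Now (6) with $k=1$ and (9) show that $\theta_n$ converges in $C^{1,\alpha}$. A second use of Privalov's theorem finishes the proof. ∎

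## 3. Concentrated pairs

**Lemma 4.** *Consider a sequence of steady pairs with $\Omega_n\to0$. Fix $j$ and translate so that $v_j^n$ attains its maximum at $0$. Suppose that $v_j^n(0)\ge c>0$ and $\operatorname{dist}(0,D^n_{j'})\to\infty$. Then, along a subsequence, the hypotheses of Lemma 3 hold with $\Sigma$ a circle centred at $0$.*

*Proof.* Put $U_n=(c_j^n-\Psi^n)/(\omega_j-2\Omega_n)$. By (2), $v_j^n=U_n1_{D_j^n}$, and $D_j^n$ is a component of $\{U_n>0\}$.

Since $\nabla U_n(0)=0$, (1) shows that $\xi_n$ is bounded. Also $U_n$ has a zero within distance $\sqrt{A_j/\pi}$ of $0$. Along a subsequence, therefore, $U_n\to U$ in $C^1_{\rm loc}$, $v_j^n\to v$ locally uniformly, and $1_{D_j^n}\rightharpoonup\rho$ weak-$*$. The limits satisfy
$$
\nabla U=-\nabla N*\rho+\xi_\infty/\omega_j,\qquad \nabla v=\rho\nabla U .
$$
Here $0\le\rho\le1$ and $m:=\int\rho\le A_j$. By Saint-Venant and Fatou, $v\in L^1$. On the nonempty open set $O=\{v>0\}$ we have $\rho=1$ and $-\Delta v=1$. Since $v$ is Lipschitz, lies in $H^1(\mathbb R^2)$ and vanishes off $O$, it is the torsion function of $O$.

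Now $\int\nabla v=0$ and $\int\rho\,\nabla N*\rho=0$, so $\xi_\infty=0$. Test $\nabla v=-\rho\,\nabla N*\rho$ against $z\chi(z/R)$, where $\chi$ is a smooth cutoff equal to $1$ near $0$. These fields are uniformly Lipschitz. Symmetrization and dominated convergence as $R\to\infty$ give
$$
\int v=\frac{m^2}{8\pi}.
$$
Since $|O|\le m$, equality holds in Saint-Venant's inequality, and $\rho=1_B$ for a disc $B$.

Thus $U$ is radial about its maximum point $0$, is positive in $B$, and vanishes on $\partial B$ with nonzero gradient. By $C^1_{\rm loc}$ convergence, the component $D_j^n$ of $\{U_n>0\}$ is bounded by a curve converging to $\partial B$ in $C^1$. Finally, $\nabla(\Psi^n-\psi_j^n)\to0$ smoothly on compact sets. ∎

**Proposition 5.** *There is an analytic arc $\mathcal A$ of steady pairs with $z_1=0$ and $z_2=d\in[d_0,\infty)$. They are strictly convex and symmetric about the $x$-axis. As $d\to\infty$, they tend to discs and $2\pi d^2\Omega\to\Gamma_1+\Gamma_2$.*

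*For some $\eta>0$, every steady pair with $z_1=0$, $z_2>0$ and $\max_j\operatorname{diam}D_j\le\eta\operatorname{dist}(D_1,D_2)$ belongs to $\mathcal A$.*

*Proof.* **Existence.** This is a variant of [HM, HH], with no symmetry imposed. Put $\varepsilon=1/d$ and $E_j=D_j-z_j$, with conformal maps $\phi_j\in X$ near $r_jw$, where $\pi r_j^2=A_j$. The field of the other patch is
$$
B_j(z)=\nabla\psi_{j'}(z+z_j)=\frac{\omega_{j'}\varepsilon}{2\pi}\int_{E_{j'}}\frac{dA(\zeta)}{\varepsilon\,\overline{(z-\zeta)}+(-1)^j}.
$$
It is analytic in $(\varepsilon,\phi_{j'})$ and vanishes at $\varepsilon=0$. Let $m_j$ be its mean over $E_j$, and define the gradient field
$$
Y_j=\omega_j\nabla N*1_{E_j}+B_j-m_j-\varepsilon\operatorname{Re}(m_2-m_1)\,z .
$$
Let $\Pi$ be the projection onto Fourier modes $|n|\ge2$. By (3), every normalized steady pair solves
$$
\Pi\big(Y_j(\phi_j)\cdot\partial_t\phi_j\big)=0,\qquad |E_j|=A_j,\qquad\int_{E_j}z=0\qquad(j=1,2).\tag{10}
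$$

Linearize at $\varepsilon=0$, $\phi_j=r_jw$, using the normal displacement (7) as the variable. The system decouples. The first equation, with values in $\Pi C^{1,\alpha}$, acts on the modes $|n|\ge2$ by the multiplier
$$
in\,\frac{\omega_jr_j}{2}\Big(1-\frac1{|n|}\Big).
$$
The other two equations determine the modes $0$ and $\pm1$. So the linearization is an isomorphism. The implicit function theorem gives a locally unique solution of (10), analytic in $\varepsilon$. By uniqueness it is symmetric about the $x$-axis, so the $m_j$ are real.

For this solution, $Y_j(\phi_j)\cdot\partial_t\phi_j$ has mean zero, being a derivative. It therefore equals $\lambda_1\cos t+\lambda_2\sin t$. Since $\int_{E_j}Y_j=0$ and $\phi_j$ is close to $r_je^{it}$, (8) forces $\lambda_1=\lambda_2=0$. We obtain a steady pair with $\xi=m_1$ and $\Omega=\varepsilon(m_2-m_1)$. The asymptotics follow, and strict convexity follows from $C^2$ closeness to circles.

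**Uniqueness.** Take normalized pairs with $\max_j\operatorname{diam}D_j/\operatorname{dist}(D_1,D_2)\to0$. Then $d\to\infty$, and (3) gives $\Omega=O(d^{-2})$.

In the first integral in (4) we may subtract the constant $\nabla\psi_{j'}(z_j)$. So the second and third terms of (4) are $O((\operatorname{diam}D_j)^2/d^2)$, and $T_j\to A_j^2/(8\pi)$. In particular, $\max v_j\ge T_j/A_j\ge c$.

By Lemmas 4 and 3, $\phi_j\to r_jw$ in $X$ along a subsequence. Local uniqueness for (10) puts these pairs on $\mathcal A$. This proves the existence of $\eta$. ∎

## 4. Proof of Theorem 1

We use the following structure theorem of Dancer and Buffoni–Toland ([Da]; [BT], Ch. 7 and the proof of Theorem 9.1.1).

> Let $\mathcal F(p,d)$ be a real-analytic map between Banach spaces, defined on an open set, with $d\in\mathbb R$. Suppose that $\partial_p\mathcal F$ is Fredholm of index zero on $Z=\mathcal F^{-1}(0)$. Let $Z_0\subset Z$ be the set where it is invertible, and $\overline{Z_0}$ its closure in $Z$. Near each of its points, $\overline{Z_0}$ is a union of finitely many arcs passing through that point. These arcs have injective analytic parametrizations. Away from that point they are disjoint and lie in $Z_0$.

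Separating the arcs at each crossing gives a one-dimensional manifold without boundary. It maps properly onto $\overline{Z_0}$, and injectively over $Z_0$.

**Step 1: the equation.** Let $p=(\Phi_1,\Phi_2,\Omega,\xi)\in X_{\rm sym}^2\times\mathbb R^2$. We work in the open set where the $\Phi_j$ are admissible, the domains have disjoint closures, and
$$
\omega_j(\omega_j-2\Omega)>0\qquad(j=1,2).\tag{11}
$$
Set
$$
F_j=\partial_t(\Psi\circ\Phi_j),\qquad \mathcal F=\big(F_1,F_2,\ |D_1|-A_1,\ |D_2|-A_2,\ z_1,\ z_2-d\big).
$$
By (6), and because the interaction kernels are nonsingular, $\mathcal F$ is analytic with values in $(C^{1,\alpha}_{\rm odd})^2\times\mathbb R^4$.

At a zero of $\mathcal F$, (2), (11) and Hopf's lemma give $\partial_\nu\Psi\neq0$ on $\partial D_j$. By Schauder theory, $\Psi$ is $C^2$ up to this curve from both sides. A $C^2$ level curve with these properties, on whose two sides a $C^1$ function solves analytic elliptic equations, is analytic ([KNS, Theorem 3.1′], used in the same way in [HMW]). So both boundaries are analytic.

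With $f_k=h_k\cdot\nu$, the derivative of $F_j$ in the direction $(h_1,h_2)$ is
$$
\partial_t\Big[(\partial_\nu\Psi)f_j+\sum_k\omega_k\int_{\partial D_k}N(\Phi_j-z')f_k(z')\,d\sigma(z')\Big].
$$
The single-layer operators are compact on $C^{2,\alpha}$. The map $\partial_t:C^{2,\alpha}_{\rm even}\to C^{1,\alpha}_{\rm odd}$ has index one. There are two scalar unknowns and four scalar equations. By (7), $\partial_p\mathcal F$ has index $2+2-4=0$.

**Step 2: $\mathcal A\subset Z_0$.** Restrict to configurations satisfying the four scalar equations. Let $q_j=m_j-\Omega z_j-\xi$ be the mean of $\nabla\Psi$ over $D_j$. By (8), $A_jq_j=i\int\Phi_jF_j\,dt$. Also
$$
Y_j(z)=\nabla\Psi(z+z_j)-q_j-\varepsilon(q_2-q_1)z .
$$
Hence a kernel vector of $\partial_p\mathcal F$ has $\dot q_j=0$, and its shape component solves the linearization of (10). For $d_0$ large, this component vanishes. Then $\dot q_1=\dot q_2=0$ gives $\dot\xi=\dot\Omega=0$. So $\partial_p\mathcal F$ is invertible on $\mathcal A$.

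**Step 3: the curve.** The component of the manifold containing $\mathcal A$ is noncompact, so it is a line, and $\mathcal A$ is one of its ends. Parametrize it by $s\in(0,\infty)$, with $\mathcal A=\{s\le1\}$. The curve does not meet $\mathcal A$ for $s>1$. It leaves every compact subset of $Z$ as $s\to\infty$. Any analytic identity valid on $\mathcal A$ persists along the curve.

If $\Gamma_1+\Gamma_2=0$, then (3) gives $\Omega=0$ on $\mathcal A$, hence everywhere, and (5) gives $\xi\neq0$. Otherwise (3) gives $\xi=-\Omega z_c$, where $z_c$ is the centre of vorticity. With Proposition 5, this proves (a) and (b).

**Step 4: $\Omega$ is bounded.** If $\omega_1\omega_2<0$, this follows from (11). Suppose $\omega_1\omega_2>0$. If $\Omega$ vanished somewhere, then $\xi=0$ there, and (5) with Saint-Venant's inequality would give
$$
(\Gamma_1+\Gamma_2)^2\le\Gamma_1^2+\Gamma_2^2,
$$
which is false. So $\Omega$ keeps the sign of the $\omega_j$, and (11) gives $|\Omega|<\frac12\min_j|\omega_j|$.

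**Step 5: stagnation.** Suppose that (c) fails. Then $|\nabla\Psi^n|\ge\delta>0$ on both boundaries along a sequence $s_n\to\infty$.

By (1) and Step 4, the fields $\nabla\Psi^n$ have a common modulus of continuity. So there is $r>0$ with the following property. In a suitably oriented square of side $2r$ about any point of $\partial D_j^n$, the level set $\{\Psi^n=c_j^n\}$ is a single graph of slope at most $1/3$.

The curve $\partial D_j^n$ is open and closed in this level set, so it contains the graph. One side of the graph lies in $D_j^n$ and has area at least $r^2$. Since $\partial D_j^n$ is connected and $|D_j^n|=A_j$, the diameters of the patches are bounded.

The disjoint intervals $D_j\cap\mathbb R$ keep their order along the curve, so $d_n$ is bounded below. If $d_n\to\infty$ along a subsequence, Proposition 5 puts these pairs on $\mathcal A$, contradicting Step 3. Thus $d_n$ is bounded. By (3) and (1), so is $\xi_n$.

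Pass to a subsequence such that the parameters converge, $\Psi^n\to\Psi$ in $C^1_{\rm loc}$, and $\partial D_j^n\to\Sigma_j$ in the Hausdorff distance. The local graph description shows that $\Sigma_j$ is a $C^1$ Jordan curve, that the convergence is in $C^1$, and that $\Sigma_j$ is a connected component of a level set of $\Psi$.

If $\Sigma_1$ met $\Sigma_2$, they would be the same component of the same level set. Both patches would then converge in measure to the same Jordan domain, contradicting their disjointness. Hence the curves are disjoint. They are not nested, again because the patches are disjoint.

Lemma 3 now gives convergence of both conformal maps in $X$. The limit satisfies (11), because $\omega_j=2\Omega$ would force $\nabla\Psi=0$ on $\Sigma_j$ by (2). So the subsequence converges in $Z$, contradicting Step 3. ∎

## 5. Proof of Theorem 2

By uniqueness, $\Phi_2(w)=d-\Phi_1(-w)$ on $\mathcal A$, and hence along the whole curve. Together with the symmetry in $y$, this gives the mirror symmetry.

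Centre the pair and write $D=D_2\Subset H$, $u=\Psi$, $\mu=c_2$ and $v=v_1+v_2$. Then
$$
u=\psi-Wx,\qquad\psi(z)=\int_DG(z,z')\,dz',\qquad G=\frac1{4\pi}\log\frac{(x+x')^2+(y-y')^2}{(x-x')^2+(y-y')^2},
$$
where $dz'$ denotes area measure. In $D$ we have $v=u-\mu$. Put $P=\int_Dx$ and $T=\int_Dv$. Identities (3) and (5) become
$$
W=\frac1{2\pi}\iint_{D\times D}\frac{x+x'}{(x+x')^2+(y-y')^2}>0,\qquad WP=2T.\tag{12}
$$
By (1) and (3), $W\le C$. Below, $c$ and $C$ are positive constants independent of $s$.

### 5.1 Monotonicity

**Lemma 6.** *Along the curve, $D=\{a<x<b,\ |y|<l(x)\}$ with $l>0$ on $(a,b)$. If $D\subset B_R(0)$, then*
$$
-u_y\ge c_RP\,xy\qquad\text{for }x,y\ge0,\ |z|\le R.\tag{13}
$$

*Proof.* Consider the property that $\nu_y\ge0$ on $\partial^+D=\partial D\cap\{y>0\}$. It holds on $\mathcal A$ and is closed in $s$. Assume it at some $s$. Since $G_y=-G_{y'}$,
$$
-u_y(z)=\int_{\partial^+D}\big[G(z,z')-G(z,\overline{z'})\big]\nu_y\,d\sigma(z').\tag{14}
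$$
For $z,z'$ in the first quadrant of $B_R(0)$, the bracket equals
$$
\frac1\pi\int_{(y-y')^2}^{(y+y')^2}\frac{xx'\,d\tau}{((x-x')^2+\tau)((x+x')^2+\tau)}\ge c_R\,xx'yy'.
$$
Since $\int_{\partial^+D}xy\,\nu_y\,d\sigma=P/2$, we obtain (13).

As $\nu=-\nabla u/|\nabla u|$, it follows that $\nu_y(t)/\sin t$ has a positive lower bound on $(0,\pi)$. This persists under symmetric $C^2$ perturbations of the boundary. So the property is also open, and it holds for all $s$. Finally, $\nu_y>0$ on $\partial^+D$ makes this arc a graph over $x$. ∎

### 5.2 An inequality on the axis

The next lemma prevents both corners and pinching on the $x$-axis.

**Lemma 7.** *On $\{y=0\}$ we have*
$$
u_x^2+2v\ge W^2.\tag{15}
$$
*Moreover, $u_x(0,0)\ge W$, $\mu\ge Wa>0$, and $D=\{u>\mu\}\cap H$.*

*Proof.* We have $u\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and $\Delta u\,\nabla u=-\nabla v$ almost everywhere in $\mathbb R^2$. Put $M=u_x^2-u_y^2+2v-W^2$. Direct differentiation gives
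$$
M_x+(2u_xu_y)_y=0,\qquad M_y-(2u_xu_y)_x=4v_y .
$$
Hence $\Delta M=4v_{yy}$. Since $M\to0$ at infinity, Liouville's theorem gives $M=4N_y*v_y$. Lemma 6 gives $yv_y\le0$, so
$$
M(x,0)=\frac2\pi\int\frac{-y'v_y(z')}{(x-x')^2+y'^2}\,dz'\ge0 .
$$
This is (15), since $u_y(x,0)=0$.

On $[0,a]\times\{0\}$ we have $v=0$, and $u_x(a,0)>0$ by Hopf's lemma. So $u_x\ge W$ on this segment, and $\mu\ge Wa$. The maximum principle then gives $u<\mu$ in $H\setminus\overline D$. ∎

### 5.3 No long tails

**Lemma 8.** *Let $L=\max l$. Then $L\le CP$ and $T\ge c$.*

*Proof.* **A lower bound for the speed.** For $0<l\le l'\le L$ and $\varsigma>0$,
$$
\int_{-l}^{l}\int_{-l'}^{l'}\frac{\varsigma\,dy'\,dy}{\varsigma^2+(y-y')^2}\ge2l\arctan\frac{l'}{\varsigma}\ge\frac{2ll'}{L+\varsigma}.
$$
At least half the area of $D$ lies in $\{x\le2P\}$. Restricting (12) to this part gives
$$
W\ge\frac{c}{L+P}.\tag{16}
$$
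Since $2T=WP$, it suffices to prove $L\le CP$. Suppose that $\lambda=P/L$ is small. Then $1/L\le CW$.

**Slices.** Let $D_y=\{x:(x,y)\in D\}$, and set
$$
p(y)=\int_{D_y}x\,dx,\qquad e(y)=\int_{D_y}\sqrt x\,dx .
$$
These functions and $|D_y|$ are even and nonincreasing in $|y|$. Also $\int p=P$ and $\int e\le\sqrt P$. For $y\ge L/2$ we have $|D_y|\le1/L\le CW$.

For $k\ge1$ define
$$
h_k=2^{-k}L,\qquad y_k=L-h_k,\qquad\theta_k=\frac{p(y_k)}{Wh_k}.
$$
From $p(L/2)\le P/L$ and Cauchy–Schwarz,
$$
\theta_1\le C\lambda,\qquad e(y_k)\le CW\sqrt{\theta_kh_k}.\tag{17}
$$
At a highest point of $\overline D$ the tangent is horizontal and $x>0$. Therefore $\theta_k\to\infty$. We will reach a contradiction by showing that $\theta_k\to0$.

**A localized identity.** Fix $k$ and put
$$
\bar y=y_k+h_k/4,\qquad D'=D\cap\{y>\bar y\},\qquad Q=\int_{D'}x .
$$
Integration by parts gives
$$
\int_{D'}xv_x=\int_{D'}(y-\bar y)v_y=-\int_{D'}v.
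$$
Hence
$$
\int_{D'}\big[2u-xu_x+3(y-\bar y)u_y\big]=2\mu|D'|\ge0 .
$$
Substituting $u=\psi-Wx$, we get
$$
WQ\le\int_{D'}\int_DK\,dz'\,dz,\qquad K=2G-xG_x+3(y-\bar y)G_y.\tag{18}
$$

Write $\tau=y-y'$. We have $|\nabla_zG|=x'/(\pi|z-z'||z+\overline{z'}|)$ and $|z+\overline{z'}|\ge\sqrt{x'|\tau|}$. Since $G=0$ at $x=0$, it follows that
$$
\max(G,\ x|G_x|)\le\tfrac1\pi\,x\sqrt{x'}\,|\tau|^{-3/2}.\tag{19}
$$

**The part $z'\in D'$.** By homogeneity, $xG_x+x'G_{x'}+\tau G_\tau=0$. So the symmetrization of $K$ in $(z,z')$ is
$$
2G-\tfrac12(xG_x+x'G_{x'})+\tfrac32\tau G_\tau=2\,\partial_\tau(\tau G).
$$
Integrate this exactly in $y$, and bound the two endpoint terms by (19). Then integrate in $y'$, over an interval of length at most $h_k$. The result is at most $Cx\sqrt{x'h_k}$. Integrating in $x,x'$ and using (17),
$$
\iint_{D'\times D'}K\le Cp(y_k)e(y_k)\sqrt{h_k}\le CWh_k\,p(y_k)\sqrt{\theta_k}.\tag{20}
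$$

**The part $y'<\bar y$.** Here $G_y\le0$. By (19), the contribution to (18) is at most
$$
\int_{\bar y}^Lp(y)\int_{-L}^{\bar y}e(y')(y-y')^{-3/2}\,dy'\,dy .
$$
Split the inner integral into three ranges.

- The range $y_k<y'<\bar y$ contributes at most $4p(y_k)e(y_k)\sqrt{h_k}$, which is bounded as in (20).
- On $y_i<y'<y_{i+1}$ with $1\le i<k$, we have $y-y'\ge h_i/8$. The contribution is at most $CQe(y_i)h_i^{-1/2}\le CWQ\sqrt{\theta_i}$.
- On $y'<y_1$, we have $y-y'\ge L/8$. The contribution is at most $CQ\sqrt P\,L^{-3/2}\le CWQ\sqrt\lambda$.

**Iteration.** Altogether,
$$
Q\le Ch_k\,p(y_k)\sqrt{\theta_k}+CQ\Big(\sqrt\lambda+\sum_{i<k}\sqrt{\theta_i}\Big).
$$
Assume inductively that $\theta_i\le4^{1-i}\theta_1$ for $i\le k$. If $\lambda$ is below an absolute constant, (17) shows that the last term is at most $Q/2$. Since $Q\ge\frac14h_k\,p(y_{k+1})$, we obtain
$$
\theta_{k+1}\le C\theta_k^{3/2}\le\theta_k/4,
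$$
again for small $\lambda$. Thus $\theta_k\to0$, a contradiction. Hence $\lambda\ge c$. ∎

### 5.4 Uniform bounds

We claim that $P$ is bounded for $s\ge1$. Otherwise $P\to\infty$ along some sequence $s_n\to\infty$.

Let $z_0=(x_0,0)\in D$ be a maximum point of $v$. Since $v(z_0)\ge T\ge c$ and $|\nabla v|\le C$, the patch contains a disc of fixed radius about $z_0$. Restricting (12) to this disc gives $W\ge c/x_0$. On the other hand, $W=2T/P\le C/P$. Hence $x_0\to\infty$.

Lemma 4 now shows that the diameters are bounded along a subsequence, while $d=2P\to\infty$. By Proposition 5 the curve returns to $\mathcal A$, which is impossible. This proves the claim.

With (12) and Lemma 8, we conclude that for $s\ge1$,
$$
c\le P\le C,\qquad c\le W\le C,\qquad L\le C .
$$
Finally, $\mu>0$ and $|D|=1$ give
$$
Wb\le\psi(b,0)\le\frac1{4\pi}\int_D\log\Big(1+\frac{4b^2}{|z'-b|^2}\Big)dz'\le C\log(2+b).
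$$
So $b\le C$, and the patches lie in a fixed ball.

### 5.5 The limit

Let $s_n\to\infty$. Along a subsequence, $u_n\to u$ in $C^1_{\rm loc}$, $W_n\to W>0$, $\mu_n\to\mu\ge0$ and $b_n\to b$. Lemmas 6 and 7 pass to the limit. They give $u_x(0,0)\ge W$ and, for $x,y\ge0$,
$$
-u_y\ge c_R\,xy\quad(|z|\le R),\qquad u_x^2+2(u-\mu)_+\ge W^2\quad(y=0).\tag{21}
$$
In particular, $\{u=\mu\}\cap H$ is a null set. Therefore $1_{D_2(s_n)}\to1_D$ in $L^1$, where now $D=\{u>\mu\}\cap H$, and $u=\int_DG-Wx$. So $D$ and its mirror image form a translating solution.

**The patches touch.** By Theorem 1(c), there is a point of $\overline H$ where $u=\mu$ and $\nabla u=0$. Suppose $\mu>0$. Then this point lies in $H$. The first inequality in (21) forces $y=0$ there, and the second then gives $0\ge W^2$. Hence $\mu=0$.

This holds for every subsequential limit, so $\mu(s)\to0$. By Lemma 7,
$$
\operatorname{dist}(D_1(s),D_2(s))=2a(s)\le2\mu(s)/W(s)\to0 .
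$$

**The shape.** We have $u(x,0)\ge0$ on $[0,b]$ and $u(x,0)\le0$ for $x\ge b$. By (21), all zeros of $u(\cdot,0)$ are simple. So it is positive on $(0,b)$ and negative on $(b,\infty)$.

Strict monotonicity in $|y|$ gives $D=\{0<x<b,\ |y|<l(x)\}$. By (21), $\nabla u\ne0$ on $\partial D\cap H$, which is therefore a single $C^1$ arc.

The function $u/x$ extends continuously to $x=0$, with value $u_x(0,y)$. This value is positive at $y=0$, tends to $-W$ as $y\to\infty$, and is strictly decreasing for $y>0$ by (21). So it has a unique zero $y_*>0$, and $l(x)\to y_*$ as $x\to0$.

**The right angle.** Since $\psi_x(0,y_*)=W$,
$$
u(x,y_*)=\int_D\big[G((x,y_*),z')-xG_x((0,y_*),z')\big]\,dz'.
$$
Let $r=|z'-iy_*|$. For $r\ge2x$ the integrand is $O(x^3/r^3)$, because $G$ is odd in $x$. The region $r<2x$ contributes $O(x^2)$ by scaling. As $u(x,l(x))=0$, we get
$$
\Big|\int_{y_*}^{l(x)}u_y(x,y)\,dy\Big|=|u(x,y_*)|\le Cx^2.\tag{22}
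$$
With (21), this gives $|l(x)-y_*|\le Cx$ for small $x$.

As in (14),
$$
-u_y(z)=\int_0^b\big[G(z,(x',l(x')))-G(z,(x',-l(x')))\big]dx',
$$
and the integrand is nonnegative for $z$ in the first quadrant. By Fatou's lemma,
$$
\liminf_{H\ni z\to iy_*}\frac{-u_y(z)}x\ge\frac1\pi\int_0^b\Big[\frac{x'}{x'^2+(l(x')-y_*)^2}-\frac{x'}{x'^2+(l(x')+y_*)^2}\Big]dx'=\infty .
$$
The integral diverges because $|l(x')-y_*|\le Cx'$ near $0$. Returning to (22), we obtain $l(x)-y_*=o(x)$, that is, $l'(0)=0$. This completes the proof of Theorem 2. ∎
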